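\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\allowdisplaybreaks
\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\br}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Annihilating particles and fractional diffusion]{Mean-field derivation of a sign-changing porous-medium equation with fractional diffusion from annihilating particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mean-field limit is determined for Brownian particles of two signs in $\R^d$, $d\ge2$, that interact through the Riesz kernel of $(-\Delta)^{-s}$ without cutoff. Equal signs repel each other, while opposite signs attract and annihilate at a distance that may be arbitrarily small. For $0<s<1$, the two species segregate, and the charge density converges for all times to the solution of the viscous sign-changing porous-medium equation with fractional pressure. For the Coulomb kernel, $s=1$, they do not segregate, and the limit is the bipolar drift-diffusion system with the recombination rate of Langevin and Debye. The proof rests on a Hardy inequality showing that few particles cannot form a bound state, on exponential counting estimates below the interparticle distance, and on two-particle test functions.
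\end{abstract}

\maketitle

\section{Introduction}

The goal of this paper is a microscopic derivation of the nonlocal porous-medium equation for a signed density,
\begin{equation}\label{1.eq}
 \pa_t\rho=\sigma\Delta\rho+\diver(|\rho|\na P),\quad P=(-\Delta)^{-s}\rho,\quad \rho(0)=\rho_0\quad\mbox{in }\R^d,
\end{equation}
where $d\ge2$ and $0<s\le1$. We have $(-\Delta)^{-s}u=\K*u$ with
$$
 \K(x)=c_{d,s}|x|^{-\alpha},\quad \alpha:=d-2s,
$$
except for $d=2$, $s=1$, where $\alpha=0$ and $\K(x)=-(2\pi)^{-1}\log|x|$.

For $\sigma=0$ and $\rho\ge0$, this is the equation of Caffarelli and V\'azquez \cite{CV}. Sign-changing solutions were constructed in \cite{BIK}. They describe dislocations of two orientations if $d=1$, $s=1/2$ \cite{BKM}, and vortices and antivortices in a superconductor if $d=2$, $s=1$ \cite{AMS,CRS,E}. In these models, $\rho=\rho^+-\rho^-$ is the difference of two particle densities, and the true mobility is $\rho^++\rho^-$. Writing $|\rho|$ instead amounts to the hypothesis that annihilation prevents the two species from coexisting. To our knowledge, this hypothesis has been deduced from the singular particle dynamics only in one dimension. We show, for $\sigma>0$ and all $d\ge2$, that it is true for $0<s<1$ and false for $s=1$.

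\subsection{Problem setting}

Consider $N$ particles with positions $X_i\in\R^d$ and fixed signs $b_i=\pm1$. With $F:=-\na\K$ and $X_{ij}:=X_i-X_j$, the living particles move according to
\begin{equation}\label{1.X}
 dX_i=\frac1N\sum_{j\neq i,\ j\text{ alive}}b_ib_jF(X_{ij})\,dt+\sqrt{2\sigma}\,dB_i,
\end{equation}
where the $B_i$ are independent Brownian motions. Two living particles of opposite sign are annihilated as soon as their distance is at most $r_N>0$; ties are resolved in the order of the labels. The process is well defined by Lemma \ref{lem.wp}. For bookkeeping, an annihilated particle continues with $dX_i=\sqrt{2\sigma}\,dB_i$ and has no further effect. We are interested in the limit of
$$
 \mu_N^\pm(t)=\frac1N\sum_{i\text{ alive},\ b_i=\pm1}\delta_{X_i(t)}.
$$
For $s=1$, it will be the drift-diffusion system
\begin{equation}\label{1.dd}
 \pa_t\rho^\pm=\sigma\Delta\rho^\pm\pm\diver\big(\rho^\pm\na\K*(\rho^+-\rho^-)\big)-\kappa\rho^+\rho^-,\quad\rho^\pm(0)=\rho_0^\pm.
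\end{equation}

\subsection{State of the art}

Our starting point is the work of Chen, Holzinger, J\"ungel, and Zamponi \cite{CHJZ}. They derive \eqref{1.eq} for $\rho\ge0$, even with a nonlinear pressure, from particles with a regularized interaction, letting first $N\to\infty$ and then $\sigma\to0$. For a single repulsive species, the exact Riesz kernel is handled by the modulated energy of Duerinckx and Serfaty \cite{Due,Ser} and, with noise, by the modulated free energy \cite{BJW,CdC}. Planar Coulomb attraction within one species is treated in \cite{BJW} and, without noise, in \cite{NS}. The energy methods do not seem to apply to \eqref{1.X}, where a single annihilation dissipates the energy $\K(r_N)/N$, on which we impose no upper bound.

For two signs, the limit with annihilation was proved on the line by van Meurs, Peletier, and Po\v{z}\'ar \cite{MPP}, using a comparison principle that is not available for $d\ge2$. In higher dimensions, there are results without annihilation, for regularized forces \cite{GMPS} and for planar Coulomb charges that separate after a collision \cite{MPS}. Van Meurs and Tardy \cite{MT} construct the stochastic Coulomb system with removal at collisions and raise the question of its mean-field limit, which they expect to be nonconservative. Theorem \ref{thm.coul} identifies the loss term.

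Reaction terms were derived for Brownian particles without forces by Sznitman \cite{Szn87} and by Hammond and Rezakhanlou \cite{HR}, from whom we take the use of two-particle test functions. The rates for ions were computed from the two-body problem by Langevin \cite{Lan} and Debye \cite{Deb}. We also use the symmetrization of pair forces familiar from point vortices \cite{Sch} and a continuation argument for a discrete $L^\infty$ norm in the spirit of \cite{HJ}.

\subsection{Main results and key ideas}

Our hypotheses are as follows:
\begin{enumerate}
\item[(H1)] Parameters: $d\ge2$, $0<s\le1$, and $\sigma>0$.
\item[(H2)] Initial data: $\rho_0^\pm\ge0$ are bounded, $\rho_0^++\rho_0^-$ is a probability density with finite first moment, and the pairs $(X_i(0),b_i)$ are independent of each other and of the noise, with $\Prob(X_i(0)\in dx,\,b_i=\pm1)=\rho_0^\pm(x)dx$.
\item[(H3)] Annihilation radius: $r_N>0$ and $\K(r_N)/(\sigma N)\to\vartheta\in(0,\infty]$.
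\end{enumerate}

Hypothesis (H3) says that the binding energy of a pair at annihilation is at least of the order of the temperature. There is no lower bound on $r_N$. Hence the results, with $\vartheta=\infty$, also hold if the radius is sent to zero before $N\to\infty$, which is the case of point particles.

We say that $\mu_N^\pm$ \emph{converges} to $\rho^\pm$ if, for all $0<t_1<T$ and $\varphi\in C_b(\R^d)$,
$$
 \sup_{t_1\le t\le T}\bigg|\int\varphi\,d\mu_N^\pm(t)-\int\varphi\rho^\pm(t)dx\bigg|\to0\quad\mbox{in probability as }N\to\infty.
$$

\begin{theorem}[Mean-field limit for $s<1$]\label{thm.frac}
Assume (H1)--(H3) and $s<1$. Equation \eqref{1.eq} with $\rho_0=\rho_0^+-\rho_0^-$ has a unique weak solution $\rho\in L^\infty(0,\infty;L^1\cap L^\infty)\cap L^2_{\rm loc}([0,\infty);H^1)$, and $\mu_N^\pm$ converges to $\rho^\pm:=\max\{\pm\rho,0\}$.
\end{theorem}

\begin{theorem}[Mean-field limit for $s=1$]\label{thm.coul}
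Assume (H1)--(H3) and $s=1$, and set
$$
 \kappa=\frac{2}{1-e^{-\vartheta}}.
$$
System \eqref{1.dd} has a unique weak solution $\rho^\pm\in L^\infty(0,\infty;L^1\cap L^\infty)$, and $\mu_N^\pm$ converges to $\rho^\pm$.
\end{theorem}

This is Debye's rate, which reduces for point particles to Langevin's value $\kappa=2$, independent of $\sigma$. If both species are present initially, both densities in \eqref{1.dd} are positive everywhere for $t>0$. The mobility is then strictly larger than $|\rho|$.

The key ideas of the proof are the following. The force dominates the noise only at distances below $N^{-1/\alpha}$, which is much smaller than $N^{-1/d}$. We stop the process when a ball of intermediate size contains more than a fixed number of particles. Until then, the singular forces act inside clusters of bounded size. The main danger is that such a cluster forms a long-lived bound state and grows. We exclude this by a Hardy inequality that uses only the homogeneity of the energy. As a consequence, the singular forces hardly displace the particles, and they can be replaced by small antisymmetric forces. For the resulting trajectories, an exponential martingale gives Poisson tails for the number of particles in a ball. A subharmonic two-particle test function proves segregation if $s<1$, and a stationary solution of the two-body problem yields the rate if $s=1$. Finally, the $L^\infty$ bound for the limit shows that the process is not stopped.

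\begin{corollary}[Propagation of chaos and limit $\sigma\to0$]\label{coro}
{\em (i)} Under (H1)--(H3), for $t>0$ and fixed $k$, the joint law of the states of $k$ particles converges weakly to $\mathrm P(t)^{\otimes k}$. Here, a state is $(X_i,b_i)$ or ``annihilated'', and $\mathrm P(t)$ has the density $\rho^\pm(t)$ on $\R^d\times\{\pm1\}$.

{\em (ii)} If $s<1$, a subsequence of the limits in Theorem \ref{thm.frac} converges in $L^1_{\rm loc}$, as $\sigma\to0$, to a global weak solution of $\pa_t\rho=\diver(|\rho|\na(-\Delta)^{-s}\rho)$, $\rho(0)=\rho_0$.
\end{corollary}

The order of the limits is that of \cite{CHJZ}. We do not treat nonlinear pressures or the deterministic particle system, and we give no convergence rate.

Section \ref{sec.pde} deals with the limit equations and Section \ref{sec.few} with systems of few particles. The limit $N\to\infty$ is performed in Section \ref{sec.mean}. Three elementary lemmas are collected in Appendix \ref{sec.aux}.

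\subsection*{Notation}

The norm of $L^p(\R^d)$ is $\|\cdot\|_p$, and $G_v(x)=(4\pi v)^{-d/2}e^{-|x|^2/(4v)}$. The positive constants $C$ and $c$ may change at each occurrence. We set
$$
 m_0=\|\rho_0^+\|_\infty+\|\rho_0^-\|_\infty,\quad \gamma=\alpha-s(1-s).
$$
Then $\gamma+1-\alpha\ge3/4$. Moreover, $d-2<\gamma<\alpha$ if $s<1$, and $\gamma=d-2$ if $s=1$. We fix a radial $\Xi\in C_0^\infty(B_1;[0,1])$ with $\Xi=1$ in $B_{1/2}$ and write $F_\delta=(1-\Xi(\cdot/\delta))F$.

\section{Analysis of equations \eqref{1.eq} and \eqref{1.dd}}\label{sec.pde}

\subsection{Existence of solutions to \eqref{1.eq}}\label{sec.ex}

Let $s<1$. For dyadic $r\le1$, the kernel $F^{(r)}=F_{r/2}-F_r$ is odd, supported in $\{r/4\le|z|\le r\}$, and satisfies $\|F^{(r)}\|_1\le Cr^{2s-1}$. Also, $F_1\in L^2\cap L^\infty$. Summation over $r$ gives
\begin{equation}\label{2.F}
 \|F*u\|_\infty\le C(\|u\|_1+[u]_{C^{1-s}}),\quad
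 \|vF*u\|_2\le C(\|v\|_2+\|v\|_\infty)\|u\|_{H^{1-s}}.
\end{equation}
Consider the Duhamel map
$$
 \rho\mapsto G_{\sigma t}*\rho_0-\int_0^t\na G_{\sigma(t-t')}*(|\rho|F*\rho)(t')dt'
$$
in the norm $\sup_{t<t_1}(\|\rho\|_1+\|\rho\|_\infty+t^{(1-s)/2}[\rho]_{C^{1-s}})$. By \eqref{2.F}, its Lipschitz constant on bounded sets is at most $Ct_1^{s/2}$. This yields a solution on a time interval that depends on $\rho_0$ only through $\|\rho_0\|_1+\|\rho_0\|_\infty$. It satisfies $F*\rho\in L^2(0,t_1;L^\infty)$, hence $\rho\in L^2(0,t_1;H^1)\cap C^0([0,t_1];L^2)$.

As in \cite{BIK,CHJZ}, we test with $\Phi'(\rho)$, where $\Phi$ is convex, $\Phi(0)=\Phi'(0)=0$, and $\Phi''$ is bounded. With $\Theta'(u)=|u|\Phi''(u)$, we obtain
\begin{equation}\label{2.ent}
 \frac{d}{dt}\int\Phi(\rho)dx+c\iint\frac{(\Theta(\rho(x))-\Theta(\rho(y)))(\rho(x)-\rho(y))}{|x-y|^{d+2-2s}}dxdy\le0.
\end{equation}
By approximation, $\|\rho\|_1$ and $\|\rho\|_\infty$ are nonincreasing. Thus the solution is global, and $\|\rho(t)\|_\infty\le m_0$.

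\subsection{Uniqueness for \eqref{1.eq}}

The particle system will provide only the following information on its limit.

\begin{proposition}[Uniqueness]\label{prop.uniq}
Let $s<1$, and let $0\le u^\pm\in L^\infty(0,\tau;L^1\cap L^\infty)$ satisfy
\begin{equation}\label{2.seg}
 \int_0^\tau\iint\frac{u^+(x)u^-(y)}{|x-y|^{\gamma+2}}dxdydt<\infty.
\end{equation}
Suppose that $u=u^+-u^-$ solves, in the sense of distributions and with $\delta$ dyadic,
$$
 \pa_tu=\sigma\Delta u-\lim_{\delta\to0}\diver\big((u^++u^-)F_\delta*u\big),\quad u(0)=\rho_0.
$$
Then $u^\pm=\max\{\pm\rho,0\}$, where $\rho$ is the solution from Section \ref{sec.ex}.
\end{proposition}

\begin{proof}
The function $z\mapsto\int u^+(x)u^-(x+z)dx$ is continuous, and $\gamma+2>d$. So \eqref{2.seg} forces $u^+u^-=0$, that is, $u^\pm=\max\{\pm u,0\}$.

{\em Step 1: Regularity.} We split the flux according to signs and scales. The part $|u|F_1*u$ belongs to $L^2((0,\tau)\times\R^d)$. The mixed part $u^\pm F^{(r)}*u^\mp$ is bounded by $Cr^{2s-1}$, and by \eqref{2.seg} its space-time $L^1$ norm is at most $Cr^{\gamma+1-\alpha}$. Its squared $L^2$ norm is thus at most $Cr^{2s+\gamma-\alpha}\le Cr^s$, and the sum over $r$ converges in $L^2$.

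For $v=u^\pm$, set $Q_r=vF^{(r)}*v$. Since $F^{(r)}$ is odd,
$$
 Q_r(x)=-\frac12\diver\int_0^1\!\!\int F^{(r)}(z)\otimes z\;v(x+(1-\xi)z)\,v(x-\xi z)\,dzd\xi.
$$
Let $0\le\beta\le1$. As $v$ is bounded and $\|v\|_{H^\beta}\le C\|u\|_{H^\beta}$, the two expressions for $Q_r$ give
$$
 \|Q_r\|_2\le Cr^{2s-1+\beta}\|u\|_{H^\beta},\quad\|Q_r\|_{H^{\beta-1}}\le Cr^{2s}\|u\|_{H^\beta}.
$$
By interpolation, $\|Q_r\|_{H^{\beta'-1}}\le Cr^s\|u\|_{H^\beta}$ for $\beta'=\min\{\beta+s,1\}$. The $L^2$ theory of the heat equation therefore improves $u\in L^2(0,\tau;H^\beta)$ to $u\in L^2(0,\tau;H^{\beta'})$. Starting from $\beta=0$, we reach $\beta=1$ in finitely many steps.

{\em Step 2: Stability.} By \eqref{2.F}, the difference $w=u-\rho$ satisfies
$$
 \frac12\frac{d}{dt}\|w\|_2^2+\sigma\|\na w\|_2^2\le\|\na w\|_2\big(\|F*\rho\|_\infty\|w\|_2+C\|w\|_{H^{1-s}}\big).
$$
Interpolation and Gronwall's lemma give $w=0$. This step also proves the uniqueness claimed in Theorem \ref{thm.frac}.
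\end{proof}

\subsection{System \eqref{1.dd}}\label{sec.dd}

Let $s=1$. Then $\|F*u\|_\infty\le C(\|u\|_1+\|u\|_\infty)$. Weak solutions in $L^\infty(0,\tau;L^1\cap L^\infty)$ satisfy Duhamel's formula, and the contraction principle in this space gives local existence and uniqueness. Each $\rho^\pm$ solves a linear equation with bounded coefficients, so it is nonnegative, and its mass does not increase. Since $\kappa\ge2$,
$$
 \pa_t\rho^\pm-\sigma\Delta\rho^\pm\pm F*(\rho^+-\rho^-)\cdot\na\rho^\pm=-(\rho^\pm)^2-(\kappa-1)\rho^+\rho^-\le0.
$$
By the maximum principle, $\rho^++\rho^-\le m_0$, and the solution is global.

\section{Analysis of few-particle systems}\label{sec.few}

We study $n$ particles with coupling constant $g>0$,
\begin{equation}\label{3.X}
 dX_i=g\sum_{j\ne i,\ j\text{ alive}}b_ib_j\frac{X_{ij}}{|X_{ij}|^{\alpha+2}}dt+\sqrt2\,dB_i,
\end{equation}
with annihilation as before. In this section, the constants depend on $n$, $d$, and $s$, but \emph{not on the signs, the (distinct) initial positions, or the annihilation radius}. Measuring lengths in units of $\ell$ and times in units of $\ell^2$ changes $g$ to $g\ell^{-\alpha}$. By Lemma \ref{lem.disp},
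\begin{equation}\label{3.move}
 \Prob\Big(\max_i\sup_{t\le h}|X_i(t)-X_i(0)|>C\ell\Big)\le Ce^{-c\ell^2/h}\quad\mbox{if }gh\le\ell^{\alpha+2}.
\end{equation}

Let $m(x)=\min_{i\ne j}|x_i-x_j|$, and let $\bar x$ be the orthogonal projection of $x\in\R^{dn}$ onto $\{\sum_ix_i=0\}\simeq\R^D$, where $D=d(n-1)$. If $|\bar x|\ge\varrho$, the particles can be split into two nonempty groups at distance at least $c\varrho$. We denote by $\tau_*$ the first annihilation time and set $\tau_R=\tau_*\wedge\inf\{t:|\bar X(t)|\ge R\}$.

\subsection{Absence of bound states}

\begin{lemma}[Occupation estimate]\label{lem.occ}
Let $\alpha>0$, $g=1$, $n\ge2$, $R\ge2$, $0<\theta\le1/2$, and $\theta\le\varrho\le R$. Then
$$
 \E\int_0^{\tau_R}1_{\{|\bar X|\le\varrho,\ m(X)\ge\theta\}}dt\le CR\varrho\log^2(R/\theta).
$$
\end{lemma}

\begin{proof}
Up to $\tau_*$, the process $\bar X$ has the generator $\Delta-\na H\cdot\na$ on $\R^D$, where $H(x)=\alpha^{-1}\sum_{i<j}b_ib_j|x_i-x_j|^{-\alpha}$. By monotone convergence, we may replace $\tau_R$ by the exit time from a smooth domain $\Omega\Subset B_R\cap\{m>0\}$, provided that the constants do not depend on $\Omega$.

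{\em Step 1: Hardy inequality.} Let $\chi(y)=y+A\min\{1,e^y\}$. Since $x\cdot\na H=-\alpha H$,
\begin{align*}
 |x|e^H\diver\Big(e^{-H}\chi(H)\frac{x}{|x|}\Big)
 &=(D-1)\chi(H)+\alpha H(\chi-\chi')(H)\\
 &=\alpha H^2+(D-1-\alpha)H+A\big((D-1)\min\{1,e^H\}+\alpha H_+\big).
\end{align*}
As $D\ge2$, this is at least $c(1+H^2)$ for large $A$. We multiply by $\phi^2e^{-H}/|x|$, integrate by parts, and use $|\chi(H)|\le C(1+|H|)$ and the Cauchy--Schwarz inequality:
\begin{equation}\label{3.hardy}
 \int\phi^2\,\frac{1+H^2}{|x|}e^{-H}dx\le CR\int|\na\phi|^2e^{-H}dx\quad\mbox{for }\phi\in H_0^1(\Omega).
\end{equation}

{\em Step 2: Green function.} The occupation density is $f=ue^{-H}$, where $u$ is the Dirichlet Green function of $-\diver(e^{-H}\na\cdot)$ with pole at the starting point. Testing with truncations of $u$, as in \cite{LSW}, gives $\int_{\{y_1<u<y_2\}}|\na u|^2e^{-H}dx=y_2-y_1$. Therefore $\phi=(u/(1+\log^2u))^{1/2}$ belongs to $H_0^1(\Omega)$, and
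$$
 \int|\na\phi|^2e^{-H}dx\le\int_0^\infty\frac{dy}{y(1+\log^2y)}=\pi.
$$
Since $1+\log^2u\le2(1+H^2)(1+\log^2f)$, inequality \eqref{3.hardy} yields
\begin{equation}\label{3.f}
 \int\frac{f}{|x|(1+\log^2f)}dx\le CR.
\end{equation}

{\em Step 3: Removal of the logarithm.} On $\{m\ge\theta/2\}$, we have $|H|+|\na H|\le C\theta^{-\alpha-1}$. Multiply $\phi e^{-H/2}$ by a Lipschitz cutoff in $m/\theta$ that equals one on $\{m\ge\theta\}$ and vanishes on $\{m\le\theta/2\}$. The product has $H^1$ norm at most $CR\theta^{-\alpha-1}$. On $\{m\ge\theta\}$, its square is at least $c\theta^{2\alpha}f/(1+\log^2f)$. The embedding $H^1\hookrightarrow L^{2+4/D}$ thus gives
$$
 \int_{\{m\ge\theta,\,f\ge1\}}f^{1+1/D}dx\le(R/\theta)^C.
$$
Hence, for a large constant $C'$, the part of $\{m\ge\theta\}$ where $|\log f|>C'\log(R/\theta)$ contributes at most $\theta$ to $\int fdx$. On the remaining part, we use \eqref{3.f}.
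\end{proof}

\begin{lemma}[No trapping]\label{lem.trap}
Let $\alpha>0$ and $g=1$. There exists $c_n>0$ such that, for $0<\theta<1$, $R\ge2$, and $n\ge2$,
\begin{equation}\label{3.trap}
 \E\int_0^{1\wedge\tau_*}1_{\{m(X)\le\theta\}}dt\le C\theta^{c_n},\qquad\E\tau_R\le CR^2\log^2R.
\end{equation}
\end{lemma}

\begin{proof}
We prove the first bound by induction on $n$; for one particle, $m=\infty$. By summation over $\theta,\theta^2,\theta^4,\ldots$, it suffices to bound the time spent in $\{\theta^2<m\le\theta\}$ for small $\theta$. Let $\varrho=\theta^\eps$ with a small $\eps>0$.

For the times at which $|\bar X|\le\varrho$, we restart at the first of them and take $R=\varrho^{-1/2}$. By \eqref{3.move}, $|\bar X|$ reaches $R$ within unit time with probability at most $Ce^{-c/\varrho}$. By Lemma \ref{lem.occ}, these times contribute at most $C\varrho^{1/2}\log^2\theta$.

For the other times, we divide $[0,1]$ into intervals of length $h=\varrho^{2\alpha+2}$. In each interval, we restart at the first time when $|\bar X|\ge\varrho$ and split the particles into two groups. By \eqref{3.move}, the groups remain at distance $c\varrho>\theta$ during time $h$, except with probability $C\exp(-c\varrho^{-2\alpha})$. While they do, the force between them is at most $Ch^{-1/2}$. We remove this force by Lemma \ref{lem.gir} and apply the induction hypothesis to each group. The total contribution is at most $Ch^{-1}\theta^{c}$, where $c=\min_{k<n}c_k/2$. For small $\eps$, this is a positive power of $\theta$.

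For the second bound, fix $\theta_0\le1/2$ with $C\theta_0^{c_n}\le1/4$. By the Markov property at integer times, the mean time spent in $\{m\le\theta_0\}$ before $\tau_R\wedge t$ is at most $\frac14(1+\E(\tau_R\wedge t))$. The remaining time is bounded by Lemma \ref{lem.occ} with $\varrho=R$. We absorb the first term and let $t\to\infty$.
\end{proof}

\subsection{Displacement and annihilation estimates}

Let $\zeta_i(t)$ be the integral over $[0,t]$ of the force on particle $i$ in \eqref{3.X}.

\begin{lemma}[Almost free motion]\label{lem.free}
Let $\alpha\ge0$. There exists $c_n'>0$ such that, for all $p\ge1$ and $g\le1$,
$$
 \Prob\Big(\max_i\sup_{t\le1}|\zeta_i(t)|>g^{c_n'}\Big)\le C(p)g^p.
$$
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n\le1$ being trivial. We may assume that $g$ is small, and we disregard events of probability $O(g^p)$ for all $p$. Let $\delta=g^\eps$ with a small $\eps>0$. We divide $[0,1\wedge\tau_*]$ into alternating phases. An inner phase lasts until $|\bar X|\ge\delta$, and an outer phase until $|\bar X|\le\delta^3$. After $\tau_*$, the induction hypothesis applies directly.

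{\em Step 1: Inner phases.} From any starting point, the mean duration is at most $C\delta^2\log^2g$. For $\alpha>0$, this is \eqref{3.trap} in the unit $g^{1/\alpha}$. For $\alpha=0$, it holds because $|\bar X|^2$ has the constant drift $2D+O(g)$. By the Markov property, the duration has an exponential tail, so the phase is shorter than $\delta^{3/2}$. In this time, the Brownian motions, and hence the center of mass, move by at most $\delta^{2/3}$. Thus $\zeta_i$ changes by at most $C\delta^{2/3}$.

{\em Step 2: Outer phases.} We use intervals of length $\delta^7$. At the start of each, the particles split into two groups, which by \eqref{3.move} remain at distance $c\delta^3$. The force between them is at most $Cg\delta^{-3\alpha-3}\le\delta^5$. By Lemma \ref{lem.gir} and the induction hypothesis, the forces within the groups change $\zeta_i$ by at most $g^c$ per interval, where $c$ does not depend on $\eps$. For small $\eps$, the change of $\zeta_i$ during the whole phase is therefore at most $\delta^4$.

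{\em Step 3: Number of phases.} A Brownian motion in $\R^D$, $D\ge2$, that starts outside $B_\delta$ avoids $B_{2\delta^3}$ during unit time with probability at least $2/3-o(1)$. By Step 2, each outer phase is the last one with conditional probability at least $1/2$. So there are at most $\log^2g$ phases, and the claim follows.
\end{proof}

\begin{lemma}[Annihilation probability]\label{lem.ann}
Let $\alpha>0$, $g=1$, and $R\ge2$. If two particles of opposite sign start at distance at most $R$, then $\Prob(\tau_*\le CR^2)\ge R^{-C}$.
\end{lemma}

\begin{proof}
Call these particles $i$ and $j$. In each of the following stages, any annihilation counts as a success. Suppose that $|X_{ij}|\le\ell$ with $\ell\ge\ell_0$, where $\ell_0$ is a large constant. By Lemma \ref{lem.free} in the unit $\ell$, we have $|X_{ij}|\le\ell/2$ after time $\ell^2$ with probability at least $c$. By iteration, $|X_{ij}|\le\ell_0$ is reached within time $2R^2$ with probability at least $R^{-C}$.

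Next, by \eqref{3.trap} and \eqref{3.move}, a configuration with $m\ge\theta_0$ and $|X_{ij}|\le C$ is reached within unit time with probability at least $1/2$. Let $\theta_1\ll\theta_0$. Since $d\ge2$, there is a curve of bounded length from $X_i$ to the sphere of radius $\theta_1$ around $X_j$ that keeps the distance $\theta_0/3$ from the other particles. Consider the event that, during unit time and up to an error $\theta_1/4$, particle $i$ follows this curve and the others rest. The forces are bounded on this event, so its probability is at least $c$ by Lemma \ref{lem.gir}.

Now $|X_{ij}|\le2\theta_1$. As long as $|X_{ij}|\le8\theta_1$ and the other particles are at distance at least $\theta_0/8$ from both, the drift of $|X_{ij}|^2$ is at most
$$
 -4(8\theta_1)^{-\alpha}+4d+C\theta_1\theta_0^{-\alpha-1}\le-1.
$$
By optional stopping, this stage ends with $|X_{ij}|=8\theta_1$ with probability at most $1/16$, and it lasts longer than $\theta_1$ with probability at most $4\theta_1$. By \eqref{3.move}, it is ended by another particle before time $\theta_1$ with probability at most $1/8$. Otherwise, it ends with an annihilation.
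\end{proof}

\section{Mean-field analysis}\label{sec.mean}

\subsection{Scales and localization}

Fix $T>0$, let $N$ be large, and set
$$
 L=\log N,\quad\eta=LN^{-1/d},\quad\eta_0=N^{-2/(d+\alpha)},\quad
 a=\begin{cases}N^{-1/\alpha+\eps}&\mbox{if }\alpha>0,\\ N^{-3}&\mbox{if }\alpha=0.\end{cases}
$$
We write $\br z=a+|z|$. A configuration of at most $N$ points is \emph{regular} if every ball of radius $\eta$ contains at most $MN\eta^d$ points and every ball of radius $\eta_0$ contains at most $n_0$ points. It is \emph{admissible} if these bounds hold with an additional factor $5^d$. Moving the points of a regular configuration by at most $\eta_0$ produces an admissible one.

The numbers $M=M(d,m_0)$ and $n_0=n_0(d,s)$ are specified in Lemma \ref{lem.stop}. After that, $\eps>0$ is chosen small in terms of $d$, $s$, and $n_0$. In particular, $r_N\ll a\ll\eta_0\ll\eta$ by powers of $N$, and
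\begin{equation}\label{4.a}
 Na^{\gamma+1}\le\eta_0^{\gamma+1-\alpha}.
\end{equation}
Constants may depend on these parameters, on $\sigma$, and on $T$, but not on $N$. An event is \emph{negligible} if its probability is $O(N^{-p})$ for all $p$.

For an admissible configuration, $x\in\R^d$, and $a\le\ell\le2$, we have
\begin{equation}\label{4.sum}
 \frac1N\sum_j\br{x-x_j}^{-\alpha}\min\Big\{1,\frac{\ell}{\br{x-x_j}}\Big\}^{1/2}\le C\ell^c,\qquad
 \sum_j\br{x-x_j}^{-\gamma-1}\le Ca^{-\gamma-1}.
\end{equation}
Indeed, in the first sum, the points within distance $\eta$ contribute at most $CN^{-1}(a^{-\alpha}+L^d\eta_0^{-\alpha})\le a^c$. A dyadic shell of radius $r\in[\eta,1]$ contributes at most $Cr^{2s}\min\{1,\ell/r\}^{1/2}$, and the remaining points at most $C\ell^{1/2}$. In the second sum, the points beyond distance $\eta_0$ contribute at most $CN\eta_0^{\alpha-\gamma-1}$, and we use \eqref{4.a}.

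An \emph{$\ell$-cluster} is a connected component of the graph that links living particles at distance at most $\ell$.

\begin{lemma}[Localization]\label{lem.loc}
Start \eqref{1.X} from an admissible configuration, and let $a\le\ell\le\eta_0/L$. Every initial $\ell$-cluster has at most $5^dn_0$ members. As long as $t\le\ell^2/L^4$ and $\sqrt{2\sigma}|B_i|\le\ell/L$ for all $i$, no particle moves by more than $C\ell/L$, and the force on a particle from the other clusters is at most $C\ell^{c-1}$.
\end{lemma}

\begin{proof}
A larger cluster would violate admissibility. Until some particle has moved by $\ell/4$, different clusters are at distance at least $\ell/2$, and the force bound follows from \eqref{4.sum}. This force causes a displacement of at most $\ell/L$. Lemma \ref{lem.disp}, applied to each cluster with the length $3\ell/L$, bounds all displacements by $C\ell/L<\ell/4$.
\end{proof}

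A failure of the condition on $B_i$ is negligible. We switch off the forces between clusters when it fails. Then Lemma \ref{lem.gir} compares the motion of one or two clusters, up to a negligible event, with that of independent isolated systems \eqref{3.X}.

\subsection{Regularized trajectories}

Let $h=a^2/L^4$ and $t_k=kh$. In step $k$, that is, for $t\in[t_k,t_{k+1}]$, we use the $a$-clusters at time $t_k$. Let $\zeta_i^k(t)$ be the integral over $[t_k,t]$ of the force on particle $i$ from its own cluster, and $\bar\zeta_i^k=\zeta_i^k(t_{k+1})$. Let $\tau$ be the minimum of $T$ and the first time at which one of the following occurs:
\begin{enumerate}
\item[(a)] $t=t_k$ for some $k$, and the living particles are not regular;
\item[(b)] $\sqrt{2\sigma}|B_i(t)-B_i(t_k)|=a/L$ or $|\zeta_i^k(t)|=a^{1+c}$ for some $i$ in the current step $k$.
\end{enumerate}
In the unit $\sqrt{\sigma h}$, the coupling constant is $Ch^{-\alpha/2}/N\le N^{-c}$. By Lemmas \ref{lem.loc} and \ref{lem.free}, stopping through (b) is negligible if the exponent $c$ in (b) is small.

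We now postpone the displacement $\bar\zeta_i^k$ and spread it evenly over the next step. With $\bar\zeta_i^{-1}=0$, define the continuous adapted process
$$
 Z_i(t)=X_i(t)-\zeta_i^k(t)-\frac{t_{k+1}-t}{h}\bar\zeta_i^{k-1},\quad t_k\le t\le t_{k+1}.
$$
For $t_k\le t<t_{k+1}$, let $I(t)=I^+(t)\cup I^-(t)$ be the set of particles that are alive at time $\max\{t_{k-1},0\}$, split according to sign. Annihilated partners thus leave $I$ together, with a delay of at most $2h$ and at distance at most $a$. We set
$$
 \nu^\pm(t)=\frac1N\sum_{i\in I^\pm(t)}\delta_{Z_i(t)},\quad\nu=\nu^++\nu^-.
$$
For $t<\tau$, we have $|Z_i-X_i|\le2a^{1+c}$, and both $(Z_i)_{i\in I}$ and the living particles are admissible. Furthermore, for $i\in I$,
\begin{equation}\label{4.Z}
 dZ_i=f_i\,dt+\sqrt{2\sigma}\,dB_i,\quad f_i=\sum_{j\in I}f_{ij},\quad f_{ij}=f_{ij}'+f_{ij}''=-f_{ji}.
\end{equation}
Here, $f_{ij}'=b_ib_jF(X_{ij})/N$ if $i$ and $j$ are alive and belong to different clusters of step $k$, and $f_{ij}''=(\bar\zeta_i^{k-1}-\bar\zeta_j^{k-1})/(h|S|)$ if they belong to the same cluster $S$ of step $k-1$. Otherwise these terms vanish. We have used $\sum_{i\in S}\bar\zeta_i^{k-1}=0$. By construction,
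\begin{equation}\label{4.f}
 |f_{ij}'|\le\frac CN\br{Z_{ij}}^{-\alpha-1},\quad|f_{ij}''|\le a^{c-1}1_{\{|Z_{ij}|\le Ca\}}.
\end{equation}
Together with \eqref{4.sum}, this gives
\begin{equation}\label{4.vir}
 \sum_{j}|f_{ij}|\min\{|Z_{ij}|,\ell\}\le C\ell^c\quad\mbox{for }a\le\ell\le2.
\end{equation}

\subsection{Counting estimates}

For $t_0,A>0$, let $\mathcal E_A$ be the event that $\|G_{\sigma t_0}*\nu(t)\|_\infty\le A$ for all $t<\tau$.

\begin{lemma}[Poisson tails]\label{lem.count}
There exist $t_0>0$, independent of $N$, and $C_d\ge1$, depending only on $d$, such that for $t\le T$, $x\in\R^d$, $a\le r\le1$, $1\le\Lambda\le a^{-d}$, $A\ge m_0+1$, and $k\ge0$,
$$
 \Prob\big(\mathcal E_A,\ \tau\ge t,\ N\nu(t)(B_{3r}(x))\ge k\big)\le(1+\Lambda/10)^{-k}\exp(1+C_dA\Lambda Nr^d).
$$
\end{lemma}

\begin{proof}
Let $\sigma t_0\le1$ and $t'=\max\{t-t_0,0\}$. For $t'\le u\le t$, set
$$
 v=r^2+\sigma(t-u),\quad\psi(u,y)=\log\big(1+\Lambda(4\pi r^2)^{d/2}G_v(y-x)\big),\quad Y_u=\sum_{i\in I(u)}\psi(u,Z_i(u)).
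$$
Then $\pa_u\psi+\sigma\Delta\psi=-\sigma|\na\psi|^2$, and removals decrease $Y$. By It\^o's formula, on $\{\tau\ge t\}$,
\begin{equation}\label{4.Y}
 Y_t\le Y_{t'}+\mathcal M_t-\frac12[\mathcal M]_t+\int_{t'}^t\sum_i\na\psi(Z_i)\cdot f_i\,du,
\end{equation}
where $\mathcal M$ is a continuous martingale that vanishes at $t'$.

Let $\Phi(y)$ be the supremum of $\sqrt v|\na\psi|+v|\na^2\psi|$ over $B_{\sqrt v}(y)$. By antisymmetry and \eqref{4.vir},
$$
 \Big|\sum_i\na\psi(Z_i)\cdot f_i\Big|\le\frac12\sum_{i,j}|f_{ij}||\na\psi(Z_i)-\na\psi(Z_j)|\le Cv^{c-1}\sum_i\Phi(Z_i).
$$
With $\xi=|y-x|/\sqrt v$, we have both $\Phi\le C\Lambda r^dv^{-d/2}e^{-\xi^2/8}$ and $\Phi\le C(1+\xi^2)$. If $v\ge\eta^2$, the first bound and admissibility give $\sum_i\Phi(Z_i)\le C\Lambda Nr^d$. If $v<\eta^2$, we use the second bound for $\xi\le L$ and the first one for $\xi>L$, and find $\sum_i\Phi(Z_i)\le CL^{2d+2}$. The integral in \eqref{4.Y} is thus at most
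$$
 Ct_0^c\Lambda Nr^d+CL^{2d+2}\eta^{c}\le\Lambda Nr^d+1
$$
if $t_0$ is small and $N$ is large.

If $t'>0$, then $Y_{t'}\le(4\pi)^{d/2}A\Lambda Nr^d$ on $\mathcal E_A\cap\{\tau\ge t\}$. If $t'=0$, independence gives $\E e^{Y_0}\le\exp((4\pi)^{d/2}m_0\Lambda Nr^d)$. Finally, $\psi(t,\cdot)\ge\log(1+\Lambda/10)$ on $B_{3r}(x)$. Since $\exp(\mathcal M-\frac12[\mathcal M])$ is a supermartingale, Markov's inequality finishes the proof.
\end{proof}

By admissibility, $\mathcal E_A$ is certain if $A$ is a large constant. We choose $\Lambda=(Nr^d)^{-1}$ if $Nr^d\le1/20$ and $\Lambda=10$ otherwise, sum the tails, and cover a given bounded set by balls of radius $r$. For $k=2,3$ and $a\le r\le1$, this gives
\begin{equation}\label{4.ru}
 \E\big[1_{\{t<\tau\}}\#\{k\mbox{-tuples of diameter}\le r\mbox{ in that set at time }t\}\big]\le CN^kr^{d(k-1)}.
\end{equation}
The tuples consist of distinct particles, and the bound holds for $(Z_i)_{i\in I}$ as well as for the living $X_i$.

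\begin{lemma}[Continuation criterion]\label{lem.stop}
For suitable $M=M(d,m_0)$ and $n_0=n_0(d,s)$, we have $\Prob(\mathcal E_{m_0+1},\,\tau<T)\to0$.
\end{lemma}

\begin{proof}
With probability tending to one, all particles start in $B_{N^2}$. They move by at most $a$ per step before $\tau$, and $h$ is bounded below by a power of $N$ that does not depend on $\eps$. To detect (a), it is therefore enough to inspect $N^p$ pairs of a grid time and a ball of radius $3\eta$ or $3\eta_0$, where $p=p(d,s)$.

For $r=\eta$, we apply Lemma \ref{lem.count} with $\Lambda=10$ and $k=MN\eta^d$, where $M=20C_d(m_0+1)$. The resulting bound $\exp(1-L^d)$ is negligible. For $r=\eta_0$, we take $\Lambda=(N\eta_0^d)^{-1}=N^{2s/(d+\alpha)}$ and $k=n_0$. The bound is $CN^{-2sn_0/(d+\alpha)}$, which is $o(N^{-p})$ for large $n_0$.
\end{proof}

\subsection{Estimates for pairs of opposite sign}

We write $\sum_{+-}$ for the sum over $i\in I^+$ and $j\in I^-$. Let $\mathcal O$ be a ball or $\R^d$, fix $0<\delta\le1/2$, and set
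$$
 \D_\delta=\frac1{N^2}\sum_{+-}\br{Z_{ij}}^{c_0-\gamma-2}1_{\{|Z_{ij}|\le\delta\}},
$$
where only particles within distance one of $\mathcal O$ are counted and $c_0>0$ is small.

\begin{lemma}[Three-particle terms]\label{lem.three}
Let $W\in C^{1,1}(\R^{2d})$ vanish unless $x,y\in\mathcal O$ and $|x-y|\le\delta$, and let $|\na^kW(x,y)|\le C\br{x-y}^{-\gamma-k}$ for $k=1,2$. Then, for $t<\tau$,
$$
 \frac1{N^2}\Big|\sum_{+-}\big(\na_xW(Z_i,Z_j)\cdot f_i+\na_yW(Z_i,Z_j)\cdot f_j\big)\Big|\le C\D_\delta.
$$
\end{lemma}

\begin{proof}
By symmetry, it suffices to treat the terms $\na_xW(Z_i,Z_j)\cdot f_{ik}$. If $k\in I^+$, we symmetrize in $i$ and $k$ and may assume that $|Z_{ij}|\le|Z_{kj}|$. Then
$$
 |\na_xW(Z_i,Z_j)-\na_xW(Z_k,Z_j)|\le C\br{Z_{ij}}^{-\gamma-2}\min\{|Z_{ik}|,\br{Z_{ij}}\}1_{\{|Z_{ij}|\le\delta\}},
$$
and we sum over $k$ using \eqref{4.vir}.

If $k\in I^-$, the term with $f_{ik}'$ is at most $CN^{-1}\br{Z_{ij}}^{-\gamma-1}\br{Z_{ik}}^{-\alpha-1}$. Let $r\le r'$ be the two numbers $\br{Z_{ij}}$ and $\br{Z_{ik}}$. Since $\gamma+1-\alpha\ge1/2$, in either order the term is at most
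\begin{equation}\label{4.rr}
 Cr^{-\gamma-2}\cdot N^{-1}(r')^{-\alpha}(r/r')^{1/2}.
\end{equation}
By \eqref{4.sum}, summation over the more distant particle gives $Cr^{c-\gamma-2}$. Finally, the terms with $f_{ik}''$, summed over $j$, are at most $Ca^{c-\gamma-2}1_{\{|Z_{ik}|\le Ca\}}$ by \eqref{4.f} and the second bound in \eqref{4.sum}.
\end{proof}

\begin{proposition}[Segregation]\label{prop.seg}
If $s<1$, then
$$
 \E\int_0^\tau\frac1{N^2}\sum_{+-}\br{Z_{ij}}^{-\gamma-2}dt\le C.
$$
\end{proposition}

\begin{proof}
{\em Step 1: Reduction to close pairs.} Let $w(z)=(a^2+|z|^2)^{-\gamma/2}\Xi(2z)$. Since $\gamma>d-2$,
$$
 \Delta w(z)\ge c\br z^{-\gamma-2}-Ca^{-\gamma-2}1_{\{|z|\le Ca\}}-C.
$$
We apply It\^o's formula to $\Psi=N^{-2}\sum_{+-}w(Z_{ij})$. By \eqref{4.sum}, $0\le\Psi\le C$, and each of the at most $N$ removals changes $\Psi$ by at most $C/N$. The forces are estimated by Lemma \ref{lem.three} with $\mathcal O=\R^d$. Since $c_0>0$, their contribution is absorbed by $c\br z^{-\gamma-2}$, up to a constant. Hence
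\begin{equation}\label{4.close}
 \E\int_0^\tau\frac1{N^2}\sum_{+-}\br{Z_{ij}}^{-\gamma-2}dt\le C+\frac{Ch}{N^2a^{\gamma+2}}\,\E\sum_{t_k<\tau}P_k,
\end{equation}
where $P_k$ is the number of living opposite pairs at distance at most $Ca$ at time $t_k$.

{\em Step 2: Close pairs lead to annihilation.} We use Lemma \ref{lem.loc} at time $t_k$ with $\ell=aL^3$, and Lemma \ref{lem.ann} with $R=CN^\eps$. For each pair counted by $P_k$, an annihilation occurs in its $\ell$-cluster within time $a^2L^2$ with conditional probability at least $N^{-C\eps}$. The constant in this exponent depends only on $d$, $s$, and $n_0$. A given annihilation is assigned in this way to at most $CL^6$ combinations of a grid time and a pair, and there are at most $N$ annihilations. Therefore $\E\sum_{t_k<\tau}P_k\le N^{1+C\eps}$. The last term in \eqref{4.close} is at most $N^{C\eps-1+\gamma/\alpha}$, which is bounded for small $\eps$ because $\gamma<\alpha$.
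\end{proof}

For every ball $\mathcal O$ and every $0<s\le1$, we conclude that
\begin{equation}\label{4.D}
 \limsup_{N\to\infty}\E\int_0^\tau\D_\delta\,dt\le C\delta^{c_0}.
\end{equation}
For $s<1$, this follows from Proposition \ref{prop.seg}. For $s=1$, we have $\gamma+2=d$ and sum \eqref{4.ru} over dyadic shells.

\subsection{Recombination rate for $s=1$}

Let $t_1<T$ and $0\le\varphi\in C_0^\infty([0,t_1)\times\R^d)$. Let $N\mathcal A(\varphi)$ be the sum of $\varphi$ over the times and places of the annihilations. With $\Gamma_r=1_{B_r}/|B_r|$, set
$$
 \mathcal Q_r=\frac1{N^2}\int_0^\tau\sum_{+-}\varphi(t,Z_j)\Gamma_r(Z_{ij})\,dt.
$$
By \eqref{4.ru}, $\E\mathcal Q_r\le C$ for $a\le r\le1$.

\begin{proposition}[Langevin--Debye rate]\label{prop.rate}
If $s=1$, then
$$
 \limsup_{N\to\infty}\E\big[1_{\{\tau>t_1\}}|\mathcal A(\varphi)-\kappa\mathcal Q_\delta|\big]\le C\delta^c.
$$
\end{proposition}

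\begin{proof}
Let $a_1=aN^{d\eps}$ and $a_2=a_1N^\eps$ if $d\ge3$, and let $a_1=N^{-2}$ and $a_2=N^{-7/4}$ if $d=2$. Then
\begin{equation}\label{4.a12}
 \frac{Na^d}{a_1^2}+\frac{N^2a_2^{2d}}{a_1^2}+\frac{a_1}{a_2}+\frac{a_2}{\eta_0}\le N^{-c}.
\end{equation}
Let $h_1=a_1^2/L^4$, and let $p(z)$ be the probability that an isolated opposite pair with initial difference $z$ annihilates within time $h_1$.

{\em Step 1: Two-body problem.} The difference has the generator $\mathcal L=2\sigma\Delta+\frac2N\na\K\cdot\na$. The function
$$
 q(z)=1-\exp\frac{\K(z)-\K(r_N)}{\sigma N}\in[0,1],\quad|z|\ge r_N,
$$
vanishes for $|z|=r_N$ and has the flux $-2\sigma\na q+\frac2Nq\na\K=\frac2N\na\K$. The probability $p_t$ of annihilation before time $t$ solves $\pa_tp_t=\mathcal Lp_t$ with boundary value one. Integrating by parts twice in $\{|z|>r_N\}$,
$$
 \frac d{dt}\int p_tq\,dz=\frac2N\int\na\K\cdot\na p_t\,dz=\frac2N,\quad\mbox{so that}\quad\int pq\,dz=\frac{2h_1}N.
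$$
The function $p$ is radial and nonincreasing, and $p(z)\le Ce^{-c|z|^2/h_1}$ for $|z|\ge a_1$. For $aL\le|z|\le a_1$, we have $q=1-e^{-\vartheta}+o(1)$, while $|B_{aL}|=o(h_1/N)$ by \eqref{4.a12}. Hence the truncation $\tilde p=(\min\{p,p(aL)\}-p(a_1))_+$ can be written as
\begin{equation}\label{4.p}
 \tilde p=(\kappa+o(1))\frac{h_1}N\int\Gamma_r\,\pi_N(dr)
\end{equation}
with a probability measure $\pi_N$ on $[aL,a_1]$.

{\em Step 2: Reduction to two bodies.} We divide time into windows of length $h_1$ and consider the windows that start before $\tau$ and the particles near the support of $\varphi$. By Lemma \ref{lem.loc}, up to a negligible event, only pairs at distance at most $a_1$ at the start of a window annihilate in it. By \eqref{4.ru}, the mean number of these pairs, summed over the windows, is at most $n_1:=CN^2a_1^d/h_1$. Those with a third particle within distance $a_2$ number at most $CN^3a_2^{2d}/h_1=o(N)$ in the mean, and we discard them.

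The external force on any other such pair is at most $CN^{-1}a_2^{1-d}+CL^d\le CN^{-1}a_2^{1-d}$, by admissibility and $N\eta_0^{d-1}=1$. By Lemma \ref{lem.gir}, its conditional annihilation probability differs from $p(X_{ij})$ by at most $e_1:=Ca_1N^{-1}a_2^{1-d}$. For two such pairs in the same window, the conditional covariance of the annihilation events is at most $Ce_1$. Note that
$$
 n_1e_1\le CNL^4(a_1/a_2)^{d-1}=o(N).
$$
The $\varphi$-weighted number of annihilations minus the sum of its conditional means over the windows is a martingale, with variance at most $CN+CNn_1e_1=o(N^2)$. Replacing $p$ by $\tilde p$ costs $CN^2(aL)^d/h_1+o(1)=o(N)$.

These estimates are uniform with respect to a shift of the windows, and the initial incomplete window contributes $O(N^2a_1^d)=o(N)$. Averaging over the shift, we obtain on $\{\tau>t_1\}$, with an error that tends to zero in the mean,
$$
 \mathcal A(\varphi)=\frac1{Nh_1}\int_0^\tau\sum_{+-,\ i,j\text{ alive}}\varphi(t,X_j)\tilde p(X_{ij})\,dt+o(1).
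$$
We insert \eqref{4.p}. The restriction to living particles can be dropped at the cost $Ch/(Na^d)=o(1)$, since an annihilated particle stays in $I$ for a time at most $2h$ and has boundedly many neighbors within distance $a_1$. For $r\ge aL$, the value $\Gamma_r(X_{ij})$ lies between $(1-o(1))\Gamma_{r-a}(Z_{ij})$ and $(1+o(1))\Gamma_{r+a}(Z_{ij})$. It remains to show that
\begin{equation}\label{4.QQ}
 \E|\mathcal Q_r-\mathcal Q_\delta|\le C\delta^c+o(1)\quad\mbox{uniformly for }a\le r\le2a_1.
\end{equation}

{\em Step 3: Proof of \eqref{4.QQ}.} Let $w=\K*(\Gamma_r-\Gamma_\delta)$. By Newton's theorem, $w$ is supported in $\overline B_\delta$, and $|\na^kw|\le C\br z^{2-d-k}$ for $k=1,2$. Moreover, $0\le w\le C\sum_\ell\br z^{2-d}1_{\{\br z\le\ell\}}$, where $\ell\in[a,4\delta]$ is dyadic. Thus $\|w*\nu\|_\infty\le C\delta^c$ by \eqref{4.sum}.

We apply It\^o's formula to $\Psi=N^{-2}\sum_{+-}\varphi(t,Z_j)w(Z_{ij})$. This is allowed for $w\in C^{1,1}$, since the drift in \eqref{4.Z} is bounded and the noise is nondegenerate. The term with $\Delta w$ equals $2\sigma(\mathcal Q_\delta-\mathcal Q_r)$. The values of $\Psi$ and the sum of its jumps are $O(\delta^c)$. The terms with derivatives of $\varphi$ and, by Lemma \ref{lem.three}, the force terms are bounded by $C\int_0^\tau\D_\delta\,dt$. By \eqref{4.rr}, the quadratic variation is at most $CN^{-1}\int_0^\tau\D_\delta\,dt$. Now \eqref{4.D} gives \eqref{4.QQ}.
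\end{proof}

\subsection{Proof of Theorems \ref{thm.frac} and \ref{thm.coul}}

{\em Step 1: Approximate equation.} For $\varphi\in C_0^\infty(\R^d)$ and $t<\tau$, It\^o's formula reads
\begin{equation}\label{4.ito}
 d\!\int\varphi\,d\nu^\pm=\Big(\sigma\int\Delta\varphi\,d\nu^\pm+\frac1N\sum_{i\in I^\pm}\na\varphi(Z_i)\cdot f_i\Big)dt+d\mathcal M^\pm-d\mathcal A^\pm.
\end{equation}
The martingales satisfy $\E\sup_t|\mathcal M^\pm|^2\le C/N$, and $\mathcal A^\pm$ jumps by $\varphi(Z_i)/N$ when $i$ leaves $I^\pm$. In particular, $\mathcal A^+-\mathcal A^-=O(a)$. We claim that
\begin{equation}\label{4.force}
 \limsup_{N\to\infty}\E\int_0^\tau\bigg|\frac1N\sum_{i\in I^\pm}\na\varphi(Z_i)\cdot f_i\mp\int\na\varphi\cdot F_\delta*(\nu^+-\nu^-)\,d\nu^\pm\bigg|dt\le C\delta^c.
\end{equation}

To see this, we split $f_{ij}$ with the cutoff $\Xi(Z_{ij}/\delta)$. The far part equals $b_ib_jF_\delta(Z_{ij})/N$ up to $C(\delta)a/N$ if both particles are alive, and the annihilated members of $I$ contribute at most $C(\delta)h$ in total. For equal signs, the near part contributes at most $C\delta^c$, by symmetrization and \eqref{4.vir}. For opposite signs, \eqref{4.f} and \eqref{4.a} give $|f_{ij}|\le CN^{-1}\br{Z_{ij}}^{c_0-\gamma-2}$ when $|Z_{ij}|\le\delta$, and \eqref{4.D} applies. This proves \eqref{4.force}. The same argument covers test functions that depend on time.

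{\em Step 2: Limit of the stopped process.} Let $\mathfrak M$ be the compact metrizable space of measures of mass at most one, with the vague topology. By Step 1, $\int\varphi\,d\nu^\pm(\cdot\wedge\tau)$ is the sum of a vanishing martingale and a process whose total variation is bounded in the mean. Hence the laws of $(\tau,\nu^+1_{\{t<\tau\}},\nu^-1_{\{t<\tau\}})$ are tight in $[0,T]\times L^1(0,T;\mathfrak M)^2$. Let $(\tau_\infty,u^+,u^-)$ be the limit in law of a subsequence. By admissibility, $u^\pm$ have uniformly bounded densities.

We take test functions that vanish for $t\ge t_1$ and work on $\{\tau_\infty>t_1\}$, with $t_1$ and the test functions in countable dense sets. For fixed $\delta$, the terms containing $F_\delta$ or $\Gamma_\delta$ pass to the limit $N\to\infty$. The remaining errors have mean at most $C\delta^c$, so they vanish almost surely as $\delta\to0$ through dyadic values.

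If $s<1$, we subtract the two equations \eqref{4.ito}. Proposition \ref{prop.seg} and Fatou's lemma give \eqref{2.seg} almost surely, so Proposition \ref{prop.uniq} applies. If $s=1$, Proposition \ref{prop.rate} shows that $u^\pm$ solve \eqref{1.dd}, and Section \ref{sec.dd} applies. In both cases, $u^\pm=\rho^\pm$ on $(0,\tau_\infty)$. Consequently, for the whole sequence,
\begin{equation}\label{4.conv}
 \int_0^\tau\bigg|\int\varphi\,d\nu^\pm(t)-\int\varphi\rho^\pm(t)dx\bigg|dt\to0\quad\mbox{in probability}.
\end{equation}

{\em Step 3: Removal of the stopping time.} For $\varphi\ge0$, the removals in \eqref{4.ito} have a sign. Thus, for $t'\le t\le\tau$,
\begin{equation}\label{4.one}
 \int\varphi\,d\nu^\pm(t)\le\int\varphi\,d\nu^\pm(t')+C(\delta)(t-t')+R_{N,\delta},\quad\limsup_{N\to\infty}\E R_{N,\delta}\le C\delta^c,
\end{equation}
where $R_{N,\delta}$ does not depend on $t'$ and $t$. We take $t'=0$ if $t$ is small, and otherwise we average over $t'$ in a short interval before $t$. By the law of large numbers, \eqref{4.conv}, and $\rho^++\rho^-\le m_0$,
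\begin{equation}\label{4.up}
 \sup_{t<\tau}\int\varphi\,d\nu(t)\le m_0\|\varphi\|_1+o(1)\quad\mbox{in probability}.
\end{equation}

In the equation for $\nu=\nu^++\nu^-$, all forces can be symmetrized. By \eqref{4.vir}, the test function $1-\Xi(\cdot/R)$ then has a drift of at most $C/R$. So the mass of $\nu(t)$ outside $B_R$ is small for large $R$, uniformly in $t<\tau$ and in probability. The translates of $G_{\sigma t_0}$ are equicontinuous, so finitely many bounds \eqref{4.up} imply that $\Prob(\mathcal E_{m_0+1})\to1$. By Lemma \ref{lem.stop}, $\Prob(\tau=T)\to1$.

{\em Step 4: End of the proof.} We average \eqref{4.one} over short intervals before and after $t$. Since $\rho^\pm$ are continuous in time with values in $L^2$, this upgrades \eqref{4.conv} to locally uniform convergence in $(0,T)$. For $\varphi\ge0$,
$$
 \int\varphi\,d\nu^\pm(t+2h)-Ca\le\int\varphi\,d\mu_N^\pm(t)\le\int\varphi\,d\nu^\pm(t)+Ca,
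$$
so the same convergence holds for $\mu_N^\pm$. The bound on the mass outside $B_R$ extends it to $\varphi\in C_b(\R^d)$. As $T$ is arbitrary, both theorems follow. \qed

\subsection{Proof of Corollary \ref{coro}}

The empirical measure of the states converges in probability to $\mathrm P(t)$. Ties at positive times have probability zero. If the ties at time zero are resolved after a uniformly random relabeling, the system is exchangeable, and (i) follows from \cite[Prop.~2.2]{Szn91}. For fixed labels, we argue directly. Condition on the labels and initial states of the particles that start within distance $r_N$ of an opposite one. Their number is $o(N)$, and $k$ given particles are not among them, with probability tending to one. The remaining particles are conditionally exchangeable, and their empirical measure has the same limit, so the same conclusion holds.

For (ii), we approximate $\Phi(u)=|u|^{1+s}$ in \eqref{2.ent}. This gives, uniformly in $\sigma$,
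$$
 \int_0^T\iint\frac{|\rho(x)-\rho(y)|^{2+s}}{|x-y|^{d+2-2s}}dxdydt\le C.
$$
Hence $\rho$ is bounded in $L^{2+s}(0,T;W^{\beta,2+s})$ with $\beta=(2-2s)/(2+s)>1-2s$. Since $\|F^{(r)}*\rho\|_{2+s}\le Cr^{2s-1+\beta}\|\rho\|_{W^{\beta,2+s}}$, the fields $F*\rho$ and the fluxes are bounded in $L^{2+s}_{\rm loc}$. By the Aubin--Lions lemma, a subsequence of $\rho$ converges strongly in $L^{2+s}_{\rm loc}$, while $F*\rho$ converges weakly. This suffices to pass to the limit in the weak formulation. \qed

\begin{appendix}
\section{Auxiliary results}\label{sec.aux}

\begin{lemma}[Well-posedness]\label{lem.wp}
For distinct initial positions and a positive annihilation radius, \eqref{1.X} and \eqref{3.X} have a unique global strong solution.
\end{lemma}

\begin{proof}
It suffices to exclude collisions of equal signs and escape to infinity between two annihilations. The attractive forces are bounded, so by Girsanov's theorem we may consider a single repulsive species, with energy $H$ and generator $\mathcal L=\Delta-\na H\cdot\na$. As in \cite{LM}, the bounded vectors $\xi_i=\sum_{k\ne i}x_{ik}/|x_{ik}|$ satisfy $(\xi_i-\xi_j)\cdot x_{ij}\ge2|x_{ij}|$. Testing $\na H$ with them gives $|\na H|\ge cm^{-\alpha-1}$, while $\Delta H\le Cm^{-\alpha-2}$. For $\alpha>0$, it follows that $\mathcal LH\le C$, and the drift is bounded on the sublevel sets of $H$. For $\alpha=0$, we have $\Delta H=0$ and $\mathcal L(H+|x|^2)\le C$. In both cases, we have a Lyapunov function.
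\end{proof}

\begin{lemma}[Change of drift]\label{lem.gir}
Let $\E_0$ refer to finitely many independent systems \eqref{3.X} on $[0,h]$, and let $\E$ refer to the same systems with an additional adapted drift bounded by $E$, where $E^2h\le C$. For every functional $0\le Y\le1$ of the trajectories,
$$
 \E Y\le C(\E_0Y)^{1/2},\quad\E_0Y\le C(\E Y)^{1/2},\quad|\E Y-\E_0Y|\le CE\sqrt h.
$$
\end{lemma}

\begin{proof}
The Girsanov density has second moment at most $\exp(CE^2h)$, in both directions. We use uniqueness in law and the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}[Displacement by antisymmetric forces]\label{lem.disp}
Let
$$
 x_i(t)=x_i(0)+W_i(t)+\int_0^t\sum_jf_{ij}\,dt',\quad1\le i\le n,\quad 0\le t\le h,
$$
where $W_i$ is continuous with $W_i(0)=0$ and oscillation at most $\ell$. Assume that $f_{ij}=-f_{ji}$, and that $|f_{ij}|\le\ell/h$ whenever $|x_i-x_j|\ge\ell$. Then $|x_i(t)-x_i(0)|\le C_n\ell$.
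\end{lemma}

\begin{proof}
We use induction on $n$, starting from $C_1=1$. The center of mass moves by at most $\ell$. Until the diameter is at least $n(2nC_{n-1}+2)\ell$, this bounds all displacements. At that time, the points split into two groups at distance at least $(2nC_{n-1}+2)\ell$. As long as the groups are at distance at least $\ell$, each of them satisfies the hypotheses with $n\ell$ in place of $\ell$, so its points move by at most $nC_{n-1}\ell$. Hence the groups never come within distance $\ell$.
\end{proof}
\end{appendix}

\end{document}
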